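\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\defeq}{\stackrel{\rm def}{=}}

\title[An FKG inequality for ideals]
{An FKG inequality for ideals, and Gaussian correlation without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1,\dots,X_k$ be jointly complex Gaussian matrices. Suppose that each
$X_j$ has independent standard entries, while the covariances between
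different matrices are arbitrary. We prove that
$$\E\prod_j f_j(s(X_j))\ \ge\ \prod_j \E f_j(s(X_j))$$
for all nonnegative functions $f_j$ of the singular values, provided that they
are all increasing or all decreasing. No convexity is assumed, and the real
analogue is false. The theorem holds more generally for the moment maps of any
compact connected groups acting unitarily on one space. The groups need not
commute.

The proof is algebraic. Bj\"orner's coefficientwise FKG inequality for
simplicial complexes extends to the Hilbert series of arbitrary homogeneous
ideals, and the Gaussian inequality is obtained by letting the degree tend to
infinity. Other consequences are a Schur positive correlation inequality for
series weighted by Kronecker coefficients, and a matrix form of Ball's complex
plank theorem.
\end{abstract}

\maketitle

\section{Introduction}

Write $\R^+$ for the nonnegative reals. For a complex $p\times q$ matrix $X$,
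let
$$s(X)=(s_1(X)\ge\dots\ge s_p(X))$$
be the square roots of the eigenvalues of $XX^*$. Such vectors are ordered
coordinatewise. A \emph{standard} complex Gaussian variable has density
$\pi^{-1}e^{-|z|^2}$, and a \emph{standard} Gaussian vector or matrix has
independent entries of this kind. Random variables are \emph{jointly complex
Gaussian} if they are complex linear combinations of the entries of one
standard vector.

Our main result, in its simplest form, is the following.

\begin{thm}\label{main}
Let $X_1,\dots,X_k$ be standard Gaussian matrices, of any sizes, whose entries
are jointly complex Gaussian. Let $f_1,\dots,f_k$ be nonnegative Borel
functions, either all increasing or all decreasing. Then
$$\E\prod_{j=1}^k f_j(s(X_j))\ \ge\ \prod_{j=1}^k \E f_j(s(X_j)).$$
\end{thm}

For instance, rearrange the entries of a standard Gaussian matrix $X$ in any
way to get a matrix $X'$. Then any increasing event for the singular values of
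$X$ is positively correlated with any increasing event for the singular values
of $X'$.

Two kinds of correlation inequality meet here. The first is the inequality of
Fortuin, Kasteleyn and Ginibre \cite{FKG}. It allows arbitrary monotone
functions, but it needs a distributive lattice and a log-supermodular weight.
The eigenvalue density of a single Wishart matrix is such a weight, so the case
$X_1=\dots=X_k$ of Theorem~\ref{main} is classical; see \cite{DH,KR}.

The second is the Gaussian correlation inequality. It allows arbitrary
covariances, but it needs convexity. Royen \cite{Roy} proved that any two
symmetric convex sets are positively correlated under a centered Gaussian
measure. This covers events such as $s_1(X_j)\le t_j$, and it contains the
earlier inequality of Khatri and \v{S}id\'ak \cite{Kha,Sid}. For complex
Gaussians, Barthe and Cordero-Erausquin \cite{BC} proved positive correlation
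of circle-invariant plurisubharmonic functions, and Arias-de-Reyna \cite{Ari}
had earlier treated products of squared moduli. These are the closest results
known to us. They do not apply to a general monotone function of the singular
values, such as the indicator of the event that the smallest singular value of
a square matrix exceeds $t$. Theorem~\ref{main} has both the arbitrary monotone
functions of the first kind and the arbitrary cross-covariances of the second.
It fails for real Gaussians (Section~7).

The way to it is through Bj\"orner's $q$-analogue of the FKG inequality
\cite{Bjo}. One of his applications says that simplicial complexes $\Delta$ and
$\Delta'$ on $n$ vertices satisfy
\begin{equation}\label{bj}
f_\Delta(q)\,f_{\Delta'}(q)\ \ll\ (1+q)^n f_{\Delta\cap\Delta'}(q),
\end{equation}
where $f_\Delta$ is the face polynomial and $\ll$ is coefficientwise
inequality. This can be read as a statement about two monomial ideals. It
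remains true for arbitrary homogeneous ideals, which need not be monomial in
any common basis. An increasing event for the singular values of a matrix is a
limit of such ideals, and the coefficient of $q^d$ becomes, as $d\to\infty$, an
integral over a sphere.

Section~2 contains the inequality for ideals. In Section~3 we apply it to
series weighted by highest weights, and in particular by Kronecker
coefficients. Section~4 prepares the passage to the limit. The general form of
the main theorem, for moment maps and for all unitarily invariant laws, is
proved in Section~5. Its applications to matrices, tensors and planks are in
Section~6.

\section{A $q$-FKG inequality for ideals}

Let $W$ be a finite-dimensional complex representation of a compact group
$\Gamma$. Let $R$ be the symmetric algebra or the exterior algebra of $W$. For
a graded representation $M=\bigoplus_{d\ge0}M_d$ with finite-dimensional pieces,
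put
$$H_M\defeq\sum_{d\ge 0}\ch(M_d)\,q^d .$$
For series $F,G$ of this type, $F\ll G$ means that every coefficient of $G-F$
is a nonnegative real combination of irreducible characters. This relation is
preserved under multiplication by any $H_M$. If $\Gamma$ is trivial, then $H_M$
is the Hilbert series and $\ll$ is coefficientwise inequality.

\begin{thm}\label{ideals}
Let $I$ and $J$ be $\Gamma$-stable homogeneous ideals of $R$. Then
$$H_I\cdot H_J\ \ll\ H_R\cdot H_{I\cap J}
\qquad\text{and}\qquad
H_{R/I}\cdot H_{R/J}\ \ll\ H_R\cdot H_{R/(I+J)} .$$
\end{thm}

The proof uses reduction to the diagonal, as in Serre \cite{Ser}, and
Nakayama's lemma. Dimension counts of this kind are familiar in commutative
algebra. Our contribution lies in the use made of this one.

\begin{proof}
Since $H_{I+J}+H_{I\cap J}=H_I+H_J$, we have
$$H_RH_{I\cap J}-H_IH_J=H_RH_{R/(I+J)}-H_{R/I}H_{R/J}.$$
So it suffices to prove the second inequality.

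Identify $R\otimes R$ with the symmetric (respectively exterior) algebra of
$W\oplus W$. Let $S$ be the subalgebra generated by the vectors $(w,-w)$, and
let $S_+$ be its part of positive degree. Then $S\cong R$ as a graded
representation. The map $(w,w')\mapsto w+w'$ induces a surjection
$R\otimes R\to R$. Its kernel is the ideal generated by $S_+$, and it sends
$I\otimes R+R\otimes J$ onto $I+J$. Hence the $S$-module
$M\defeq R/I\otimes R/J$ satisfies
$$M/S_+M\ \cong\ R/(I+J).$$
By complete reducibility, $S_+M$ has a graded $\Gamma$-stable complement $N$ in
$M$. Induction on the degree shows that $M=SN$. Thus multiplication
$S\otimes N\to M$ is surjective, and it preserves degrees and commutes with
$\Gamma$. The series of its kernel is
$$H_SH_N-H_M=H_RH_{R/(I+J)}-H_{R/I}H_{R/J}.\qedhere$$
\end{proof}

Intersections and sums of ideals are ideals, so induction gives the following.

\begin{cor}\label{many}
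For $\Gamma$-stable homogeneous ideals $I_1,\dots,I_k$ of $R$,
$$\prod_j H_{I_j}\ll H_R^{\,k-1}H_{I_1\cap\dots\cap I_k}
\qquad\text{and}\qquad
\prod_j H_{R/I_j}\ll H_R^{\,k-1}H_{R/(I_1+\dots+I_k)} .$$
\end{cor}

Inequality \eqref{bj} is the case of Theorem~\ref{ideals} in which $R$ is the
exterior algebra of $\C^n$ and the two ideals are spanned by the nonfaces of
$\Delta$ and $\Delta'$. From now on $R=\Sym(W)$.

\section{Series weighted by highest weights}

Let $K$ be a compact connected Lie group acting unitarily on a
finite-dimensional Hermitian space $W$. We use standard facts about its
representations, for which see \cite{Kna}. Let $\mathfrak k$ be the Lie algebra
of $K$. The elements of $\fp\defeq i\mathfrak k$ act by Hermitian operators.
Fix a $K$-invariant inner product $(\ ,\ )$ on $\fp$. Choose a maximal torus
with Lie algebra $\mathfrak t$, put $\fa\defeq i\mathfrak t$, and choose a
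closed Weyl chamber $\fa^+\subseteq\fa$. The inner product lets us regard
weights as elements of $\fa$.

Let $\mathcal C$ be the cone of nonnegative real combinations of the weights of
$W$. For $a,b\in\fa$ we write
$$a\le b\quad\text{if}\quad b-a\in\mathcal C .$$
The words \emph{increasing} and \emph{decreasing}, for functions and for sets,
refer to this preorder. If $K$ is a product of unitary groups and all weights
of $W$ have nonnegative coordinates, then every coordinatewise increasing
function is increasing in this sense.

We regard $R_d=\Sym^d(W)$ as a subspace of $W^{\otimes d}$, with the induced
inner product, and we declare different degrees to be orthogonal. Let
$\Lambda\subseteq\fa^+$ be the set of highest weights that occur in $R$, and let
$R_{(\la)}$ be the isotypic component of type $\la\in\Lambda$. These components
are graded and mutually orthogonal. For a set $A\subseteq\fa$ put
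$$R_A\defeq\bigoplus_{\la\in A\cap\Lambda}R_{(\la)} .$$

\begin{lem}\label{upset}
If $A\cap\Lambda$ is an increasing subset of $\Lambda$, then $R_A$ is a
$K$-stable homogeneous ideal. If it is a decreasing subset, then $R_A$ is the
orthogonal complement of such an ideal.
\end{lem}

\begin{proof}
Let $V_\la$ be irreducible with highest weight $\la$. Every irreducible
constituent of $W\otimes V_\la$ has highest weight $\la+\omega$ for some weight
$\omega$ of $W$. Since $W\cdot R_{(\la)}$ is a quotient of
$W\otimes R_{(\la)}$, it is contained in the sum of the $R_{(\mu)}$ with
$\mu\ge\la$. This proves the first statement. The second follows by passing to
the complement of $A$.
\end{proof}

\begin{thm}\label{weights}
For $u:\Lambda\to\R^+$ let
$F(u)\defeq\sum_{\la\in\Lambda}u(\la)H_{R_{(\la)}}$, with characters taken for
$\Gamma=K$. If $g,h:\Lambda\to\R^+$ are both increasing or both decreasing, then
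$$F(g)\cdot F(h)\ \ll\ F(1)\cdot F(gh).$$
\end{thm}

\begin{proof}
Both sides are bilinear in $g$ and $h$, and each coefficient involves only
finitely many $\la$. Writing $g=\int_0^\infty 1_{\{g>t\}}\,dt$, and likewise for
$h$, we may assume that $g$ and $h$ are the indicators of sets $A$ and $B$. If
these are increasing, apply the first inequality of Theorem~\ref{ideals} to
$R_A$ and $R_B$. If they are decreasing, apply the second one to
$R_{\Lambda\setminus A}$ and $R_{\Lambda\setminus B}$.
\end{proof}

Here is an example. Let $Y$ be the set of partitions, ordered by containment.
Let $s_\la$ be the Schur function and $f_\la$ the number of standard tableaux
of shape $\la$. For partitions $\la,\mu,\nu$ of the same integer $n$, let
$\kappa_{\la\mu\nu}$ be the Kronecker coefficient of the symmetric group $S_n$.
The sums below run over all $n\ge0$ and all $\la,\mu,\nu\vdash n$.

\begin{cor}\label{kron}
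For $u:Y^3\to\R^+$ let
\begin{align*}
F(u)&\defeq\sum u(\la,\mu,\nu)\,\kappa_{\la\mu\nu}\,
 s_\la(x)s_\mu(y)s_\nu(z),\\
G(u;t)&\defeq\sum u(\la,\mu,\nu)\,\kappa_{\la\mu\nu}\,
 f_\la f_\mu f_\nu\,\frac{t^n}{(n!)^3}.
\end{align*}
Let $g,h:Y^3\to\R^+$ be both increasing or both decreasing. Then
$F(1)F(gh)-F(g)F(h)$ is a nonnegative combination of the products
$s_\la(x)s_\mu(y)s_\nu(z)$, and
$$G(g;t)\cdot G(h;t)\ \ll\ e^t\cdot G(gh;t).$$
\end{cor}

\begin{proof}
Let $K=U(m)^3$ act on $W=\C^m\otimes\C^m\otimes\C^m$. The character of
$\Sym^n(W)$ is $\sum\kappa_{\la\mu\nu}s_\la(x)s_\mu(y)s_\nu(z)$, with $m$
variables in each alphabet; see \cite[Exercise 7.78]{EC2}. Theorem~\ref{weights}
gives the first statement in degrees at most $m$, and $m$ is arbitrary. For the
second, apply the ring homomorphism $s_\la\mapsto f_\la/|\la|!$ in each
alphabet and keep track of the degree by $t$. Finally, $G(1;t)=e^t$ because
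$$\sum_{\la,\mu,\nu\vdash n}\kappa_{\la\mu\nu}f_\la f_\mu f_\nu
=\sum_{\la,\mu\vdash n}(f_\la f_\mu)^2=(n!)^2 .\qedhere$$
\end{proof}

The weight in Corollary~\ref{kron} is not log-supermodular. The triples
$(2,2,2)$ and $(11,11,2)$ lie in its support, and their join $(21,21,2)$ does
not. So the corollary is not an instance of the FKG inequality on $Y^3$.

With two tensor factors in place of three, the same proof gives the inequality
for poissonized Plancherel measure in \cite[Section 6]{Bjo}, together with a
Schur positive refinement. On the lattice $Y$ itself, Chan, Chen, Pak and
Soskin \cite{CCPS} have proved a Schur positive four functions theorem. It
allows general weights, which our method does not.

\section{Highest weights in large degree}

We keep the notation of Section~3. The \emph{moment map} $\Phi:W\to\fp$ is
defined by
$$(\Phi(z),H)=\langle Hz,z\rangle\qquad\text{for all }H\in\fp .$$
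Let $\si(z)$ be the unique element of $\fa^+$ that is conjugate to $\Phi(z)$
under $K$. We call it the \emph{spectrum} of $z$. The map $\si$ is continuous,
and $\si(rz)=r^2\si(z)$ for $r\ge0$.

Two lemmas convert dimensions into probabilities. Both express well-known
principles. The second is a general form of the spectrum estimation theorem of
Keyl and Werner \cite{KW}; compare also Heckman \cite{Hec}. We give short
proofs. The orthogonal projection onto a subspace $T$ is denoted by $P_T$.

\begin{lem}\label{average}
Let $z$ be uniformly distributed on the unit sphere of $W$. For every subspace
$T\subseteq\Sym^d(W)$,
$$\E\,\|P_T\,z^{\otimes d}\|^2=\frac{\dim T}{\dim\Sym^d(W)} .$$
\end{lem}

\begin{proof}
The average of the projections onto the lines $\C z^{\otimes d}$ has trace $1$
and commutes with $U(W)$, which acts irreducibly on $\Sym^d(W)$. By Schur's
lemma it is $1/\dim\Sym^d(W)$ times the identity. Multiply by $P_T$ and take
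the trace.
\end{proof}

\begin{lem}\label{lln}
For a unit vector $z\in W$ and $d\ge1$, let $p(\la)$ be the squared norm of the
component of $z^{\otimes d}$ in $R_{(\la)}$. Then $p$ is a probability
distribution on $\Lambda$, and
$$\sum_\la p(\la)\,\Big|\frac{\la}{d}-\si(z)\Big|^2\ \le\ \frac cd ,$$
where $c$ does not depend on $z$ or $d$.
\end{lem}

\begin{proof}
Put $v=z^{\otimes d}$ and $\si=\si(z)$. Let $H_1,\dots,H_m$ be an orthonormal
basis of $\fp$, and let $c$ be the sum of the squares of their operator norms on
$W$. An element $H\in\fp$ acts on $W^{\otimes d}$ as the sum of its actions on
the $d$ factors. Hence
$$\langle Hv,v\rangle=d\,\langle Hz,z\rangle,\qquad
\langle H^2v,v\rangle=d(d-1)\langle Hz,z\rangle^2+d\,\|Hz\|^2 .$$

The Casimir operator $\sum_iH_i^2$ acts on $V_\la$ by the scalar
$|\la|^2+2(\la,\rho)\ge|\la|^2$, where $\rho$ is half the sum of the positive
roots. Also $\sum_i\langle H_iz,z\rangle^2=|\Phi(z)|^2=|\si|^2$. Therefore
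\begin{equation}\label{second}
\sum_\la p(\la)|\la|^2\ \le\ \sum_i\langle H_i^2v,v\rangle
\ \le\ d^2|\si|^2+cd .
\end{equation}

Next take $H=\Phi(z)$. It is conjugate to $\si\in\fa^+$, so its largest
eigenvalue on $V_\la$ is $(\la,\si)$. Therefore
\begin{equation}\label{first}
\sum_\la p(\la)(\la,\si)\ \ge\ \langle Hv,v\rangle
=d\,(\Phi(z),\Phi(z))=d\,|\si|^2 .
\end{equation}
Expanding the square and using \eqref{second} and \eqref{first}, we obtain
$\sum_\la p(\la)|\la-d\si|^2\le cd$.
\end{proof}

\section{A correlation inequality for moment maps}

Now let $K_1,\dots,K_k$ be compact connected Lie groups, each acting unitarily
on the same space $W$. No relation between the actions is assumed. The objects
attached to $K_j$ are denoted by $\fa_j$, $\fa_j^+$, $\mathcal C_j$ and $\si_j$.

\begin{thm}\label{general}
Let $f_j:\fa_j^+\to\R^+$ be Borel functions, either all increasing or all
decreasing. Let $(Z_1,\dots,Z_k)$ be a random vector in $W^k$ whose law is
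invariant under the unitary group of $W^k$. Then
\begin{equation}\label{sphere}
\E\prod_{j=1}^k f_j(\si_j(Z_j))\ \le\ \E\prod_{j=1}^k f_j(\si_j(Z_1)).
\end{equation}
In particular, if $Z$ is a standard Gaussian vector in $W$, then
\begin{equation}\label{gauss}
\prod_{j=1}^k\E f_j(\si_j(Z))\ \le\ \E\prod_{j=1}^k f_j(\si_j(Z)).
\end{equation}
\end{thm}

\begin{proof}
Inequality \eqref{gauss} is the case of \eqref{sphere} in which the $Z_j$ are
independent copies of $Z$. To prove \eqref{sphere} we make three reductions.

(i) The law of $(Z_1,\dots,Z_k)$ is a mixture of uniform measures on spheres
centered at the origin. Replacing $f_j(a)$ by $f_j(r^2a)$ preserves
monotonicity. So we may assume that $(Z_1,\dots,Z_k)$ is uniform on the unit
sphere of $E\defeq W^k$.

(ii) By the formula $f_j=\int_0^\infty1_{\{f_j>t\}}\,dt$ and Tonelli's theorem,
we may assume that $f_j$ is the indicator of a Borel set
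$A_j\subseteq\fa_j^+$.

(iii) Choose compact sets $D_j\subseteq A_j$ such that
$\Prob(\si_j(Z_j)\in A_j\setminus D_j)$ is as small as we like. Put
$B_j=D_j+\mathcal C_j$ in the increasing case and $B_j=D_j-\mathcal C_j$ in the
decreasing case. The cone $\mathcal C_j$ is finitely generated, so $B_j$ is
closed. Moreover $D_j\subseteq B_j\cap\fa_j^+\subseteq A_j$.

It therefore suffices to prove the following.

\medskip
\noindent{\bf Claim.} \emph{Let $B_j\subseteq\fa_j$ be nonempty closed sets,
all increasing or all decreasing. Then}
$$\Prob\big(\si_j(Z_j)\in B_j\text{ for all }j\big)\ \le\
\Prob\big(\si_j(Z_1)\in B_j\text{ for all }j\big).$$

Fix $\eps>0$ and $d\ge1$. Let $B_j^\eps$ be the set of points of $\fa_j$ within
distance $\eps$ of $B_j$. This set and its dilate $dB_j^\eps$ are monotone in
the same direction as $B_j$. Let $U_j\subseteq R=\Sym(W)$ be the sum of the
$K_j$-isotypic components whose highest weights lie in $dB_j^\eps$.

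By Lemma~\ref{upset}, in the increasing case every $U_j$ is a homogeneous
ideal. In the decreasing case $U_j=I_j^\perp$ for homogeneous ideals $I_j$, and
then $\bigcap_jU_j=(\sum_jI_j)^\perp$. In both cases Corollary~\ref{many}, with
the trivial group, gives
\begin{equation}\label{hilb}
H_{U_1}\cdots H_{U_k}\ \ll\ H_{U_1\cap\dots\cap U_k}\,H_R^{\,k-1}.
\end{equation}
Identify $\Sym(E)$ with $R^{\otimes k}$. Let $T$ and $T'$ be the degree $d$
parts of
$$U_1\otimes\dots\otimes U_k\qquad\text{and}\qquad
(U_1\cap\dots\cap U_k)\otimes R\otimes\dots\otimes R ,$$
respectively. Comparing coefficients of $q^d$ in \eqref{hilb}, we find that
\begin{equation}\label{dims}
\dim T\le\dim T' .
\end{equation}

We let $K_j$ act on $E$ in two ways: on the $j$th summand only, and on the
first summand only. The spectrum of $z=(z_1,\dots,z_k)$ is $\si_j(z_j)$ for the
former action and $\si_j(z_1)$ for the latter. For these two actions, let $P_j$
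and $P_j'$ be the orthogonal projections of $\Sym^d(E)$ onto the sum of the
isotypic components with highest weight in $dB_j^\eps$.

The projections $P_1,\dots,P_k$ commute, since they come from actions on
different summands, and their product is $P_T$. The space $T'$ lies in the
range of every $P_j'$. Hence, for a unit vector $z\in E$ and
$v=z^{\otimes d}$,
\begin{equation}\label{proj}
\|P_Tv\|^2\ \ge\ 1-\sum_j\big(1-\|P_jv\|^2\big),\qquad
\|P_{T'}v\|^2\ \le\ \min_j\|P_j'v\|^2 .
\end{equation}

Apply Lemma~\ref{lln} to these $2k$ actions on $E$, with a common constant $c$,
and put $\delta=c/(d\eps^2)$. Chebyshev's inequality gives
\begin{align*}
\si_j(z_j)\in B_j\quad&\Longrightarrow\quad\|P_jv\|^2\ge1-\delta,\\
\si_j(z_1)\notin B_j^{2\eps}\quad&\Longrightarrow\quad\|P_j'v\|^2\le\delta .
\end{align*}
Insert these bounds in \eqref{proj} and average over the unit sphere of $E$. By
Lemma~\ref{average},
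\begin{align*}
\frac{\dim T}{\dim\Sym^d(E)}
&\ \ge\ \Prob\big(\si_j(Z_j)\in B_j\text{ for all }j\big)-k\delta,\\
\frac{\dim T'}{\dim\Sym^d(E)}
&\ \le\ \Prob\big(\si_j(Z_1)\in B_j^{2\eps}\text{ for all }j\big)+\delta .
\end{align*}
Now use \eqref{dims}, let $d\to\infty$, and then let $\eps\to0$. Since the $B_j$
are closed, the sets $B_j^{2\eps}$ decrease to $B_j$. This proves the Claim,
and with it the theorem.
\end{proof}

\section{Matrices, tensors and planks}

\begin{proof}[Proof of Theorem~\ref{main}]
All entries of all the matrices are linear functionals of one standard Gaussian
vector $Z$ in a Hermitian space $W$. Let $X_j$ have size $p_j\times q_j$. Its
entries are independent and standard, so the corresponding functionals are
orthonormal. Thus there is an orthogonal decomposition
$$W\cong\C^{p_j\times q_j}\oplus W_j$$
in which $X_j$ is the first component of $Z$. Let $K_j=U(p_j)$ act by left
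multiplication on the first summand and trivially on $W_j$. The nonzero weights
are the coordinate vectors, so the order of Section~3 is the coordinatewise
order. We have $\langle HX,X\rangle=\tr(HXX^*)$. With the trace form as inner
product, the moment map is therefore $X_jX_j^*$, and
$$\si_j(Z)=\big(s_1(X_j)^2,\dots,s_{p_j}(X_j)^2\big).$$
The theorem follows from \eqref{gauss}.
\end{proof}

Other groups give other inequalities. We begin with tori.

\begin{cor}\label{torus}
Let $Y_1,\dots,Y_k$ be jointly complex Gaussian vectors, each with independent
coordinates. Write $|Y_j|$ for the vector of moduli of the coordinates of
$Y_j$. If the Borel functions $f_j\ge0$ are all increasing or all decreasing,
then
$$\E\prod_jf_j(|Y_j|)\ \ge\ \prod_j\E f_j(|Y_j|).$$
\end{cor}

\begin{proof}
Discard the coordinates that vanish and rescale the others to be standard.
Argue as above, with $K_j$ the torus that rotates the coordinates of $Y_j$
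separately.
\end{proof}

In geometric terms, two complete Reinhardt domains in $\C^n$ are positively
correlated under the standard Gaussian measure even if they are defined with
respect to different orthonormal bases. Neither domain has to be convex, or
even pseudoconvex.

A random vector is \emph{associated} if any two bounded increasing Borel
functions of it have nonnegative covariance.

\begin{cor}
The following random vectors are associated.
\begin{enumerate}
\item The singular values of all $m$ flattenings
$\C^{p_i}\otimes\bigotimes_{l\ne i}\C^{p_l}$ of a standard Gaussian tensor in
$\C^{p_1}\otimes\dots\otimes\C^{p_m}$, taken together.
\item The eigenvalues of $A$, $B$ and $A+B$, taken together. Here $A=XX^*$ and
$B=X'X'^*$, for independent standard Gaussian matrices $X,X'$ with the same
number of rows.
\end{enumerate}
\end{cor}

\begin{proof}
Use \eqref{gauss} with $k=2$ and $K_1=K_2=K$. For (1), take
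$K=U(p_1)\times\dots\times U(p_m)$. For (2), let
$K=U(p)\times U(q)\times U(q')$ act on
$(\C^p\otimes\C^q)\oplus(\C^p\otimes\C^{q'})$. In both cases the weights have
nonnegative coordinates. The spectrum consists of the squared singular values
in (1), and of the listed eigenvalues, up to zeros, in (2).
\end{proof}

Theorem~\ref{general} on a single sphere also has a consequence in which no
probabilities appear.

\begin{cor}\label{plank}
For any $w_1,\dots,w_k\in W$ there is a vector $z\in W$ such that
$$\|z\|^2\le\sum_j\|w_j\|^2\qquad\text{and}\qquad
\si_j(z)\ge\si_j(w_j)\quad\text{for all }j .$$
\end{cor}

\begin{proof}
We may assume that $r^2\defeq\sum_j\|w_j\|^2$ is positive. Let $A_j$ be the open
$\eps$-neighborhood of $\si_j(w_j)+\mathcal C_j$, which is an increasing set.
Let $(Z_1,\dots,Z_k)$ be uniform on the sphere of radius $r$ in $W^k$. The event
that $\si_j(Z_j)\in A_j$ for all $j$ is open and contains $(w_1,\dots,w_k)$, so
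it has positive probability. By \eqref{sphere}, there is a $z$ with
$\|z\|\le r$ and $\si_j(z)\in A_j$ for all $j$. Let $\eps\to0$ and pass to a
convergent subsequence.
\end{proof}

For matrices this reads as follows. Let $L_j:\C^n\to\C^{p_j\times q_j}$ be
linear maps, each with orthonormal coordinate functionals. Let
$M_j\in\C^{p_j\times q_j}$ satisfy $\sum_j\tr(M_jM_j^*)\le1$. Then there is a
vector $z$ in the unit ball of $\C^n$ with
$$s_i(L_jz)\ \ge\ s_i(M_j)\qquad\text{for all $i$ and $j$}.$$
The case of $1\times1$ matrices is Ball's complex plank theorem \cite{Bal}.

\section{Remarks}

{\bf 1.} The real analogues of Theorem~\ref{main} and Corollary~\ref{torus} are
false. Let $x$ be a standard real Gaussian vector in $\R^2$. Let $x_1,x_2$ be
its coordinates, and let $y_1,y_2$ be its coordinates in a basis rotated by
$\pi/4$. Every direction is within the angle $\pi/8$ of one of the four axes.
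Hence
$$\Prob\big(|x_1|,|x_2|,|y_1|,|y_2|\ge t\big)
\le\Prob\Big(\|x\|\ge\frac{t}{\sin(\pi/8)}\Big)=e^{-(2+\sqrt2)t^2}.$$
For large $t$ this is smaller than
$\Prob(|x_1|\ge t)^4=e^{-(2+o(1))t^2}$.

\medskip
{\bf 2.} In Corollary~\ref{torus}, the independence within each $Y_j$ cannot be
dropped. Let $a$ and $w$ be independent standard complex Gaussians. Let $A_m$ be
the event that $|a+\zeta w|\ge t$ for all $2^m$th roots of unity $\zeta$. As $m$
grows, $A_m$ decreases to the event $\big||a|-|w|\big|\ge t$. The probability of
this event is $2\,\E e^{-(t+|w|)^2}$, which is less than $e^{-t^2}$ for large
$t$. Fix $t$ and $m$ with $\Prob(A_m)<e^{-t^2}$. Since
$\Prob\big(A_m\bigm||w|<\eps\big)\to e^{-t^2}$ as $\eps\to0$, the events $A_m$
and $|w|\ge\eps$ are negatively correlated for small $\eps$.

\medskip
{\bf 3.} Theorem~\ref{general} does not contain Royen's theorem, even for
circle-invariant convex sets, and Theorem~\ref{ideals} does not contain the FKG
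inequality with general weights. The groups served only to produce homogeneous
ideals $I$ for which $\|P_{I_d}\,z^{\otimes d}\|^2$ approaches the indicator of
a given set. This suggests the following problem.

\smallskip
{\bf Question:} Which circle-invariant subsets of $\C^n$ can be approximated by
homogeneous ideals in this way?

\end{document}
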